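# Randomly ordered product formulas and Hamiltonian simulation at the spectral norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a bound for randomly ordered products of exponentials in which the terms enter only through the norm of their sum and the sum of their squared norms. The bound does not depend on the dimension, and it remains true when one ordering is used many times. It follows that these two quantities can replace the sum of the norms in the cost of Hamiltonian simulation. In particular, every $n$-qubit Hamiltonian $H$ given as a combination of $L$ Pauli strings can be simulated for time $t$ with $\tilde O(nL(1+\|H\|t))$ gates, with polylogarithmic dependence on the precision. The corresponding bound for qubitization has the 1-norm of the coefficients in place of $\|H\|$, and this can be larger by a factor $\sqrt L$. For the Lie–Trotter formula we also show that our error bound has the exact order, and we find the limit distribution of the leading error term.

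## 1. Introduction

The simulation of quantum dynamics by products of exponentials goes back to Lloyd [17]. One is given Hermitian matrices $H_1,\dots,H_L$ whose exponentials are easy to implement, and one wants to implement $e^{-itH}$, where $H=\sum_jH_j$. Several general methods are available. The oldest uses the formulas of Suzuki [23]; see Berry *et al.* [2] and Childs *et al.* [12]. Others use truncated Taylor series [3], qubitization [14, 20] or random sampling of the terms [6]. For an unstructured Hamiltonian, the known cost of each of them is governed by
$$\lambda:=\sum_{j=1}^L\|H_j\|.$$
The speed of the evolution, however, is governed by $\|H\|$, which may be much smaller.

Whether the cost can be made proportional to $\|H\|t$ is a basic question in the subject. When $H$ is accessed through its matrix entries, it was raised by Childs [9], and was studied by Childs and Kothari [10] and by Low [19]. When $H$ is given as a sum of terms, much work has gone into finding decompositions whose 1-norm is close to its spectral lower bound; see Loaiza *et al.* [18]. To our knowledge, no general method was known that replaces $\lambda$ by $\|H\|$ and keeps the cost nearly linear in both $L$ and $t$.

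Some partial results exist. Childs, Ostrander and Su [11] showed that a random ordering of the terms improves Suzuki's formulas, and Chen *et al.* [8] extended this to single realizations. Their bounds still require at least $tL\max_j\|H_j\|$ time steps. Chen and Brandão [7] obtained bounds in terms of 2-norms for $k$-local Hamiltonians, provided that the input state is typical or the coefficients are random.

In this article we show that, after one random permutation of the terms, $\lambda$ can be replaced by
$$\|H\|+\Big(\sum_{j=1}^L\|H_j\|^2\Big)^{1/2}. \tag{1}$$
Nothing is assumed about locality, the coefficients or the input state. For a sum of distinct Pauli strings, (1) is at most $2\|H\|$, so for these Hamiltonians the question above has a positive answer, up to logarithmic factors.

To see why the ordering matters, consider the Lie–Trotter formula with the terms ordered by a permutation $\tau$. As $\delta\to0$,
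$$e^{-i\delta H_{\tau(L)}}\cdots e^{-i\delta H_{\tau(1)}}-e^{-i\delta H}=-\frac{\delta^2}{2}C_\tau+O(\delta^3),\qquad C_\tau:=\sum_{k<j}[H_{\tau(j)},H_{\tau(k)}]. \tag{2}$$
For a bad ordering, $C_\tau$ has size $\lambda^2$. For a random ordering it is a matrix-valued $V$-statistic. Its linear part involves the terms through $H$ and a sum of squares, and its degenerate part involves sums of squares only. Thus $\lambda$ disappears from the leading term.

This alone does not allow a step $\delta$ larger than $1/\lambda$, since all higher terms must then be controlled as well. Moreover, high-order formulas run through the same ordering several times, which destroys the independence used in concentration bounds for matrix products such as [16]. We handle both difficulties with one inequality. For elements $a_1,\dots,a_L$ of any unital Banach algebra, with sum $a$,
$$\big\|\mathbb E\,e^{a_{\tau(1)}}\cdots e^{a_{\tau(L)}}-e^{a}\big\|\le e^{\|a\|}\Big(e^{2\sum_j\|a_j\|^2}-1\Big). \tag{3}$$
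Applied in a tensor power of the matrix algebra, (3) bounds all moments of all product formulas at complex times. Cauchy's estimates then give the error bounds.

We stress that our bounds do not supersede the commutator bounds of [12], which are better for geometrically local systems. We also prove no lower bound on the number of gates.

The article proceeds as follows. Section 2 introduces two notions of error for random circuits and compares the costs of the known methods with ours. In Section 3 we prove (3), give examples, derive error bounds for product formulas, and examine the leading term in (2). In Section 4 we use (3) to write $H$, up to an exponentially small error, as a linear combination of unitaries with nearly minimal 1-norm. This yields our main result, Theorem 4.3, and its specialization to Pauli sums, Corollary 4.4.

## 2. The notions of statewise and uniform error

Throughout, $H_1,\dots,H_L$ are Hermitian $D\times D$ matrices with sum $H$, and $\|\cdot\|$ is the operator norm. We fix numbers $h\ge0$ and $\sigma>0$ with
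$$\|H\|\le h,\qquad \sum_j\|H_j\|^2\le\sigma^2,$$
and we put $\Lambda:=h+\sigma$. The permutation $\tau$ is uniformly distributed, and $\mathbb E$ denotes the average over $\tau$.

A *pass* with parameter $z\in\mathbb C$ is one of the two products
$$U_\tau(z):=e^{-izH_{\tau(L)}}\cdots e^{-izH_{\tau(1)}},\qquad V_\tau(z):=e^{-izH_{\tau(1)}}\cdots e^{-izH_{\tau(L)}}.$$
Since $U_\tau(z)^*=V_\tau(-\bar z)$, the adjoint of a pass is a pass. A *product formula* is a function
$$W(z)=W_1(c_1z)\cdots W_R(c_Rz),$$
where each $W_\nu$ is $U_\tau$ or $V_\tau$, with the same $\tau$ throughout, and the $c_\nu$ are real with sum 1. We write $\gamma:=\sum_\nu|c_\nu|\ge1$. The formula has *order* $p$ if $W(z)=e^{-izH}+O(z^{p+1})$ for every ordering. A single pass has order 1. Suzuki's formula [23] of order $p=2k$ has $\gamma\le R=2\cdot5^{k-1}$.

For a matrix $X$ depending on $\tau$, define the *statewise norm* and the *uniform norm* by
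$$\|X\|_{\rm s}:=\sup_{\|\psi\|=1}\big(\mathbb E\|X\psi\|^2\big)^{1/2}=\|\mathbb E X^*X\|^{1/2},\qquad \|X\|_{\rm u}:=\big(\mathbb E\|X\|^2\big)^{1/2}.$$
We will use the following elementary facts.

1. We have $\|X\|_{\rm s}\le\|X\|_{\rm u}\le\sqrt D\,\|X\|_{\rm s}$.
2. Both norms are unchanged if $X$ is multiplied by a random unitary on the left or by a non-random unitary on the right.
3. Both norms are unchanged if $X$ is replaced by $X\otimes1$, so the input may be entangled with a reference system.

A statewise error $\varepsilon$ means that, for each input, the random circuit has root mean square error at most $\varepsilon$. The averaged channel is then within $2\varepsilon$ of the ideal one in diamond norm, which is the usual criterion for randomized simulation. A small uniform error means that most orderings work for all inputs at once.

Table 1 compares the costs for a sum of $L$ distinct Pauli strings. Because $\lambda\le\sqrt L\|H\|$ in this case, the last two known methods in the table give the bounds $L\|H\|^2t^2/\varepsilon$ and $L^{3/2}\|H\|t$.

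**Table 1.** Cost of simulating a Pauli sum for time $t$ with diamond norm error $\varepsilon$, when $\|H\|t\ge1$. Here $b=\max_j\|H_j\|$. Logarithms, constants depending on $p$, and the factor $n$ for one Pauli rotation are omitted.

| Method | Cost |
|---|---|
| Suzuki formula, any ordering [2, 12] | $L\lambda t\,(\lambda t/\varepsilon)^{1/p}$ |
| Suzuki formula, random ordering [11] | $L^2bt\,\max\{(Lbt/\varepsilon)^{1/(2p+1)},(bt/\varepsilon)^{1/p}\}$ |
| Random sampling [6] | $\lambda^2t^2/\varepsilon$ |
| Qubitization [14, 20] | $L\lambda t$ |
| Theorem 3.7 (no ancillas) | $L\Vert H\Vert t\,(\Vert H\Vert t/\varepsilon)^{1/p}$ |
| Corollary 4.4 | $L\Vert H\Vert t$ |

## 3. Inequality (3): Proof, examples, and applications

### 3.1. The inequality and its consequences for passes

**Theorem 3.1.** *Inequality (3) holds for all elements $a_1,\dots,a_L$ of a unital complex Banach algebra $\mathcal A$.*

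**Proof.** Put $s_j:=\|a_j\|$ and $r_j:=e^{a_j}-1-a_j$, so that $\|r_j\|\le e^{s_j}-1-s_j$. The *symmetrized product* of $b_1,\dots,b_k\in\mathcal A$ is the average of their products in all $k!$ orders. It is symmetric and multilinear, and its norm is at most $\prod_l\|b_l\|$.

Let $x_1,\dots,x_L,y_1,\dots,y_L$ be commuting indeterminates. Define a linear map $S$ from polynomials to $\mathcal A$ as follows. We set $S(1)=1$, and $S$ sends a monomial to the symmetrized product of its factors, with $a_j$ substituted for $x_j$ and $r_j$ for $y_j$. Under $\tau$, the members of any subset of $\{1,\dots,L\}$ appear in uniformly random order. Expanding the product therefore gives
$$\mathbb E\,e^{a_{\tau(1)}}\cdots e^{a_{\tau(L)}}=S\Big(\prod_j(1+x_j+y_j)\Big). \tag{4}$$

Let $x:=\sum_jx_j$. For a monomial $M$, let $|M|$ be its value at $x_j=s_j$ and $y_j=e^{s_j}-1-s_j$. By multilinearity, $S(x^kM)$ is the symmetrized product of $k$ copies of $a$ and of the factors of $M$. Hence
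$$S(x^k)=a^k,\qquad \|S(x^kM)\|\le\|a\|^k|M|. \tag{5}$$

As formal power series, $\prod_j(1+x_j+y_j)=e^x\prod_jf_j$, where
$$f_j:=(1+x_j+y_j)e^{-x_j}=1+\sum_{k\ge2}(-1)^{k-1}\frac{k-1}{k!}x_j^k+y_je^{-x_j}.$$
Note that $f_j$ has no term linear in $x_j$ alone. Write $\prod_jf_j=\sum_M\kappa_MM$, with constant term 1. The $f_j$ involve disjoint sets of variables, so
$$\sum_M|\kappa_M|\,|M|=\prod_j\Big(1+(s_je^{s_j}-e^{s_j}+1)+(e^{s_j}-1-s_j)e^{s_j}\Big)=\prod_j\big(1+(e^{s_j}-1)^2\big).$$

We claim that $1+(e^s-1)^2\le e^{2s^2}$ for $s\ge0$. If $s\ge1$, the left-hand side is at most $e^{2s}$. If $s\le1$, then $(e^s-1)^2\le(s+s^2)^2\le2s^2+2s^4\le e^{2s^2}-1$. This proves the claim.

Now apply $S$ to the formal identity, one degree at a time. By (5) the resulting series converges absolutely, and (4) equals
$$\sum_M\kappa_M\sum_{k\ge0}\frac{S(x^kM)}{k!}.$$
The monomial $M=1$ contributes $e^a$. The remaining monomials contribute at most $e^{\|a\|}(e^{2\sum_js_j^2}-1)$ in norm. ∎

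**Remark 3.2.** Splitting off $e^x$ is the classical device of Weierstrass's primary factors. For real numbers, bounds on elementary symmetric polynomials in terms of the sum and the sum of squares were given by Gopalan and Yehudayoff [15]. What we need in addition is (5), which says that symmetrization preserves the cancellation in $a$.

The next corollary allows the ordering to be reused, in either direction.

**Corollary 3.3.** *Let $W_1(z_1),\dots,W_R(z_R)$ be passes with the same $\tau$, and put $\zeta:=\sum_\nu|z_\nu|$. Then*
$$\big\|\mathbb E\,W_1(z_1)\cdots W_R(z_R)-e^{-i(z_1+\dots+z_R)H}\big\|\le e^{\zeta h}\big(e^{2\zeta^2\sigma^2}-1\big). \tag{6}$$
*In particular, the expectation has norm at most $e^{\zeta h+2\zeta^2\sigma^2}$.*

**Proof.** Let $\mathcal A_\nu$ be the algebra of $D\times D$ matrices if $W_\nu=V_\tau$, and its opposite algebra if $W_\nu=U_\tau$. Give $\mathcal A:=\mathcal A_1\otimes\dots\otimes\mathcal A_R$ the projective norm, that is, the infimum of $\sum_l\prod_\nu\|X_{l,\nu}\|$ over all representations $\sum_lX_{l,1}\otimes\dots\otimes X_{l,R}$. Then $\mathcal A$ is a unital Banach algebra. The linear map
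$$\mu(X_1\otimes\dots\otimes X_R):=X_1\cdots X_R,$$
with ordinary matrix multiplication on the right, has norm at most 1.

Let $a_j:=\sum_\nu1\otimes\dots\otimes(-iz_\nu H_j)\otimes\dots\otimes1$, with the non-trivial entry in position $\nu$. Then $\|a_j\|\le\zeta\|H_j\|$ and $\|\sum_ja_j\|\le\zeta h$. Furthermore,
$$e^{a_{\tau(1)}}\cdots e^{a_{\tau(L)}}=\bigotimes_\nu W_\nu(z_\nu),\qquad e^{\sum_ja_j}=\bigotimes_\nu e^{-iz_\nu H}.$$
Apply Theorem 3.1 and then $\mu$. ∎

**Corollary 3.4.** *Let $W$ be a product formula, let $z\in\mathbb C$, and put $\zeta:=\gamma|z|$. Then*

(a) $\|W(z)\|_{\rm s}\le\exp(\zeta h+4\zeta^2\sigma^2)$,

(b) $\|W(z)-e^{-izH}\|_{\rm s}\le\sqrt{12}\,\zeta\sigma\exp(\zeta h+4\zeta^2\sigma^2)$,

(c) $\|W(z)\|_{\rm u}\le\sqrt e\,\exp\big(\zeta h+4(1+\log D)\zeta^2\sigma^2\big)$.

**Proof.** Write $W=W(z)$. For an integer $q\ge1$, the matrix $(W^*W)^q$ is a product of passes whose parameters have total modulus $2q\zeta$. Corollary 3.3 gives
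$$\|\mathbb E(W^*W)^q\|\le\exp(2q\zeta h+8q^2\zeta^2\sigma^2).$$
The case $q=1$ is (a). For (c), take $q=\lfloor1+\log D\rfloor$ and use
$$\|W\|_{\rm u}^{2q}\le\mathbb E\operatorname{tr}(W^*W)^q\le D\,\|\mathbb E(W^*W)^q\|,\qquad D^{1/(2q)}\le\sqrt e.$$

For (b), put $E:=e^{-izH}$ and $\Delta:=W-E$. Then
$$\mathbb E\Delta^*\Delta=(\mathbb EW^*W-E^*E)-(\mathbb E\Delta)^*E-E^*(\mathbb E\Delta).$$
We apply (6) to $W^*W$ and to $W$, and use $\|E\|\le e^{\zeta h}$. The norm of the right-hand side is then at most
$$e^{2\zeta h}\big[(e^{8\zeta^2\sigma^2}-1)+2(e^{2\zeta^2\sigma^2}-1)\big]\le12\zeta^2\sigma^2e^{2\zeta h+8\zeta^2\sigma^2},$$
where we used $e^u-1\le ue^u$. ∎

### 3.2. Examples

**Example 3.5 (Pauli sums).** Let $H_j=\beta_jP_j$, with real $\beta_j$ and distinct Pauli strings $P_j$ on $n$ qubits. The strings are orthogonal with respect to the trace, so
$$\sum_j\|H_j\|^2=2^{-n}\operatorname{tr}H^2\le\|H\|^2.$$
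Thus we may take $\sigma=h$, and $\lambda\le\sqrt L\|H\|$.

The latter is an equality for pairwise anticommuting strings with equal coefficients. A large gap is in fact typical. For any $L$ distinct strings and most choices of signs $\beta_j=\pm1$, we have $\lambda=L$ and $\|H\|=O(\sqrt{nL})$; see Tropp [24].

**Example 3.6 (A bad ordering).** Let $\mathsf X,\mathsf Y,\mathsf Z$ be the Pauli matrices, and fix $\sigma_0>0$. Put $b:=\sigma_0/(2\sqrt N)$, and take $N$ copies of each of $b\mathsf X$, $b\mathsf Z$, $-b\mathsf X$, $-b\mathsf Z$. Then $H=0$, we may take $\sigma=\sigma_0$, and $\lambda=2\sqrt N\sigma_0$. In the order listed, $C_\tau=2N^2b^2[\mathsf Z,\mathsf X]$ has norm $\lambda^2/4$. So no error bound in terms of (1) can hold for all orderings.

### 3.3. Error bounds for product formulas

**Theorem 3.7.** *Let $W$ be a product formula of order $p\ge1$, let $t>0$, and let $r$ be a positive integer. Put $\theta:=2\gamma\Lambda t/r$.*

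(i) *If $\theta\le1$, then*
$$\|W(t/r)^r-e^{-itH}\|_{\rm s}\le10\gamma\sigma t\,\theta^p.$$

(ii) *Put $\Lambda_D:=h+\sigma\sqrt{1+\log D}$ and $\theta_D:=2\gamma\Lambda_Dt/r$. If $\theta_D\le1$, then*
$$\|W(t/r)^r-e^{-itH}\|_{\rm u}\le14\gamma\Lambda_Dt\,\theta_D^{\,p}.$$

(iii) *If $\theta\le1$ and a fresh independent ordering is drawn for each of the $r$ steps, then the averaged channel differs from conjugation by $e^{-itH}$ by at most $54\gamma(\sigma^2/\Lambda)t\,\theta^p$ in diamond norm.*

**Proof.** Put $\Delta(z):=W(z)-e^{-izH}$ and $\delta:=t/r$. The function $\Delta$ is entire and vanishes to order $p+1$ at 0. Applying the maximum principle to $\Delta(z)/z^{p+1}$, we get, in any norm and for $\delta\le\rho$,
$$\|\Delta(\delta)\|\le(\delta/\rho)^{p+1}\max_{|z|=\rho}\|\Delta(z)\|. \tag{7}$$
We also have
$$W(\delta)^r-e^{-itH}=\sum_{k=0}^{r-1}W(\delta)^{r-1-k}\,\Delta(\delta)\,e^{-ik\delta H}.$$
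The left factors are unitary, and the right factors are unitary and non-random. So the total error is at most $r$ times the error of one step, in either norm of Section 2.

(i) Take $\rho=1/(2\gamma\Lambda)$, so that $\delta/\rho=\theta$. On $|z|=\rho$ we have $\zeta=1/(2\Lambda)$, and hence $\zeta h+4\zeta^2\sigma^2\le1$. By Corollary 3.4(b), $\|\Delta(z)\|_{\rm s}\le\sqrt3\,e\,\sigma/\Lambda\le5\sigma/\Lambda$. Now (7) gives
$$\|\Delta(\delta)\|_{\rm s}\le5(\sigma/\Lambda)\theta^{p+1},$$
and it remains to multiply by $r$.

(ii) Take $\rho=1/(2\gamma\Lambda_D)$. By Corollary 3.4(c), $\|\Delta(z)\|_{\rm u}\le e^{3/2}+e^{1/2}\le7$ on $|z|=\rho$. Conclude as in (i).

(iii) With $\rho$ as in (i), inequality (6) gives $\|\mathbb E\Delta(z)\|\le\sigma^2/\Lambda^2$ on $|z|=\rho$. By (7), $\|\mathbb E\Delta(\delta)\|\le(\sigma/\Lambda)^2\theta^{p+1}$.

We now use the usual mixing argument, as in [11]. Let $\omega$ be a pure state of the system and a reference system. With $E=e^{-i\delta H}$ and $\Delta=\Delta(\delta)$,
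$$\mathbb E\,W(\delta)\omega W(\delta)^*-E\omega E^*=(\mathbb E\Delta)\omega E^*+E\omega(\mathbb E\Delta)^*+\mathbb E\Delta\omega\Delta^*.$$
The trace norm of this is at most $2\|\mathbb E\Delta\|+\|\Delta\|_{\rm s}^2\le27(\sigma/\Lambda)^2\theta^{p+1}$. The diamond norm errors of the $r$ independent steps add. ∎

**Remark 3.8.** (i) In parts (i) and (ii) of the theorem, one ordering is drawn once and used for the whole circuit. Statewise error $\varepsilon$ is reached with $O(L(1+\Lambda t+\Lambda t(\sigma t/\varepsilon)^{1/p}))$ exponentials, where the constant depends only on the formula.

(ii) If $\|H_j\|\le b$ for all $j$, we may take $h=Lb$ and $\sigma=\sqrt Lb$. Part (iii) then gives the error $O(bt(Lbt/r)^p)$, which recovers the cost obtained in [11]. The gain over [11] comes from using the true size of $\|H\|$.

### 3.4. The leading error term

We now show that Theorem 3.7(i) has the exact order for the Lie–Trotter formula, and we describe the law of $C_\tau$ in (2). Write $|X|^2:=X^*X$. For a matrix-valued function $f$ on $[0,1]$ and $l\ge1$, put
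$$S_l(f):=-2\pi l\int_0^1f(u)\cos(2\pi lu)\,du,\qquad K_l(f):=2\pi l\int_0^1f(u)\sin(2\pi lu)\,du.$$

**Theorem 3.9.** (i) *We have*
$$\mathbb E|C_\tau|^2=\frac13\sum_j\big|[H_j,H]\big|^2+\frac13\sum_{j<k}\big|[H_j,H_k]\big|^2.$$

(ii) *Fix $D$, and let the terms depend on $L\to\infty$. Assume that $\max_j\|H_j\|\to0$, $\sum_jH_j\to H_\infty$ and $\sum_jH_j\otimes H_j\to\Gamma$. Let $B$ be the centered Gaussian process of Hermitian matrices with $\mathbb EB(u)\otimes B(v)=(u\wedge v-uv)\Gamma$. Then $C_\tau$ converges in distribution to*
$$\sum_{l\ge1}\frac{2}{\pi l}\,\big[S_l(B),\,K_l(B)-H_\infty\big]. \tag{8}$$

The series (8) is Lévy's expansion of the stochastic area, here of the Brownian bridge $uH_\infty+B(u)$.

**Proof.** (i) Let $T_1,\dots,T_L$ be independent and uniform on $(0,1)$, and let $\tau$ list the indices in increasing order of the $T_j$. Then $C_\tau=\sum_{j,k}\operatorname{sgn}(T_j-T_k)H_jH_k$. With $g(u,v):=\operatorname{sgn}(u-v)-2(u-v)$, this splits into a linear and a degenerate part:
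$$C_\tau=\sum_j(2T_j-1)[H_j,H]+\sum_{j<k}g(T_j,T_k)[H_j,H_k]. \tag{9}$$
The kernel $g$ integrates to zero in each variable. Hence the scalar coefficients in (9) are centered and pairwise uncorrelated. Each has variance $1/3$, which proves (i).

(ii) In $L^2$ we have
$$2u-1=-\sum_{l\ge1}\frac{2\sin(2\pi lu)}{\pi l},\qquad g(u,v)=\sum_{l\ge1}\frac{2\sin(2\pi l(u-v))}{\pi l}.$$
Let $C^{(N)}$ be obtained from (9) by keeping only the terms with $l\le N$. The omitted tails are again centered and degenerate, and their squared $L^2$ norms are at most $1/N$. As in (i),
$$\|C_\tau-C^{(N)}\|_{\rm s}^2\le(4\sigma^2h^2+2\sigma^4)/N.$$
Here $h$ and $\sigma$ can be chosen independently of $L$, because $\sum_j\operatorname{tr}H_j^2$ converges.

Following the method of Beutner and Zähle [4], we integrate by parts to express $C^{(N)}$ as a continuous functional of the empirical process $A(u):=\sum_j(\mathbf 1\{T_j\le u\}-u)H_j$. This gives $\sum_j\sin(2\pi lT_j)H_j=S_l(A)$ and $\sum_j\cos(2\pi lT_j)H_j=K_l(A)$. Therefore
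$$C^{(N)}=\sum_{l\le N}\frac2{\pi l}\,[S_l(A),K_l(A)-H].$$
By Lindeberg's theorem, $(S_l(A),K_l(A))_{l\le N}$ converges in distribution to $(S_l(B),K_l(B))_{l\le N}$. By the continuous mapping theorem, $C^{(N)}$ converges to the $N$th partial sum of (8).

The matrices $S_l(B),K_l(B)$, $l\ge1$, are independent and centered, each with covariance $\Gamma/2$. So (8) converges in $L^2$. The claim follows from Billingsley [5], Theorem 3.2. ∎

**Example 3.10 (Sharpness).** To the terms of Example 3.6 add $N$ copies of $(h/N)\mathsf Y$. Then $H=h\mathsf Y$, and we may take $\sigma^2=\sigma_0^2+h^2/N$. By Theorem 3.9(i),
$$\|C_\tau\|_{\rm s}^2\ge\frac{4\sigma_0^2h^2+\sigma_0^4}{3}\ge\frac4{15}\sigma_0^2(h+\sigma_0)^2.$$
Hence the statewise error of one Lie–Trotter step is at least $(1+o(1))\,\sigma_0(h+\sigma_0)\delta^2/\sqrt{15}$ as $\delta\to0$. Theorem 3.7(i) gives the upper bound $20\sigma(h+\sigma)\delta^2$. Letting $N\to\infty$, we see that this bound is sharp up to a constant for every ratio of $h$ to $\sigma$.

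## 4. The use of inequality (3) for block encodings

The cost in Theorem 3.7 contains a small power of $t/\varepsilon$. To remove it, we recover $H$ from the derivative of a pass at zero. Linear combinations of product formulas were introduced into Hamiltonian simulation by Childs and Wiebe [13], and Chebyshev nodes were used to keep them well conditioned by Low, Kliuchnikov and Wiebe [21]. The new point is that Corollary 3.4 allows the nodes to be spread on a scale set by $h$ and $\sigma$ instead of $\lambda$.

Let $m$ be an odd positive integer. For $k=0,\dots,m$ put
$$x_k:=\cos\frac{k\pi}m,\qquad w_k:=\frac{(-1)^{k+(m-1)/2}\,d_k}{m\,x_k^2},$$
where $d_0=d_m=1/2$ and $d_k=1$ otherwise. Further, put
$$\alpha:=e^2\big(h+2\sigma\sqrt m\big),\qquad \eta:=m/\alpha,$$
and define the Hermitian matrix
$$B_\tau:=\frac1\eta\sum_{k=0}^mw_k\,\frac i2\big(U_\tau(\eta x_k)-U_\tau(\eta x_k)^*\big). \tag{10}$$

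**Theorem 4.1.** *The matrix $B_\tau$ is a linear combination of $2(m+1)$ unitary passes, with coefficients whose moduli sum to $\alpha$, and*
$$\|B_\tau-H\|_{\rm s}\le\alpha e^{-m}.$$

The proof uses the following classical differentiation formula. We include the short argument.

**Lemma 4.2.** *Every polynomial $P$ of degree at most $m$ satisfies $P'(0)=\sum_kw_kP(x_k)$. Moreover, $\sum_k|w_k|=m$.*

**Proof.** Let $T_m$ be the Chebyshev polynomial, so that $T_m(x_k)=(-1)^k$ and $T_m'(0)=(-1)^{(m-1)/2}m$. The even polynomial $\omega(x):=(x^2-1)T_m'(x)$ has the zeros $x_0,\dots,x_m$, none of which is 0. Chebyshev's differential equation gives $\omega'=xT_m'+m^2T_m$, and hence $\omega'(x_k)=(-1)^km^2/d_k$.

The Lagrange polynomial $\omega(x)/(\omega'(x_k)(x-x_k))$ therefore has derivative $-\omega(0)/(x_k^2\omega'(x_k))=w_k$ at 0. This proves the first claim. The second follows on taking $P=T_m$, since the numbers $w_kT_m(x_k)$ all have the same sign. ∎

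**Proof of Theorem 4.1.** The first claim follows from Lemma 4.2 and $m/\eta=\alpha$. For the second, consider the entire function
$$G(z):=\frac i2\big(U_\tau(z)-V_\tau(-z)\big)=\sum_{l\ge1}G_lz^l.$$
We have $G_1=H$ and $B_\tau=\eta^{-1}\sum_kw_kG(\eta x_k)$. By Lemma 4.2, the terms with $l\le m$ contribute exactly $H$. Thus
$$\|B_\tau-H\|_{\rm s}\le\alpha\sum_{l>m}\|G_l\|_{\rm s}\,\eta^l.$$

Let $\rho:=e^2\eta=m/(h+2\sigma\sqrt m)$ and $u:=h/(h+2\sigma\sqrt m)$. Then
$$\rho h+4\rho^2\sigma^2=mu+m(1-u)^2\le m.$$
By Corollary 3.4(a), $\|G(z)\|_{\rm s}\le e^m$ on $|z|=\rho$. Cauchy's estimate gives $\|G_l\|_{\rm s}\le e^m\rho^{-l}$, and so
$$\|B_\tau-H\|_{\rm s}\le\alpha e^m\sum_{l>m}e^{-2l}\le\alpha e^{-m}.\qquad∎$$

A unitary $Q$ acting on $a$ ancilla qubits and the system is a *block encoding* of $B/\alpha$ if $(\langle0|\otimes1)Q(|0\rangle\otimes1)=B/\alpha$. We use the following result of Low and Chuang [20], in the form given by Gilyén *et al.* ([14], arXiv version, Theorem 58 and Corollary 60).

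> Let $Q$ be a block encoding of $B/\alpha$ with $a$ ancillas, where $B$ is Hermitian. For $t>0$ and $0<\varepsilon'\le1/2$, there is a circuit with $a+O(1)$ ancillas that is a block encoding of a matrix within $\varepsilon'$ of $e^{-itB}$ in operator norm. It makes $O(\alpha t+\log(1/\varepsilon'))$ calls to $Q$, $Q^*$ or their controlled versions, and uses $O(a)$ further one- and two-qubit gates per call.

By a *controlled exponential* we mean a gate $\sum_y|y\rangle\langle y|\otimes e^{-i\vartheta_yH_j}$, where $y$ runs over the basis states of the ancilla register and the $\vartheta_y$ are real.

**Theorem 4.3.** *Let $t>0$ and $0<\varepsilon\le1/2$. Let $m$ be the least odd integer with $m\ge2\log(e+30\Lambda t/\varepsilon)$, and put*
$$N:=\big(h+\sigma\sqrt m\big)t+\log(1/\varepsilon).$$
*For every $\tau$ there is a circuit $\mathcal C_\tau$ with $\log_2m+O(1)$ ancillas, $O(LN)$ controlled exponentials and $O(mN)$ other one- and two-qubit gates, such that the following hold.*

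(i) *For every unit vector $\psi$, possibly entangled with a reference system,*
$$\Big(\mathbb E\big\|\mathcal C_\tau(|0\rangle\otimes\psi)-|0\rangle\otimes e^{-itH}\psi\big\|^2\Big)^{1/2}\le\varepsilon.$$
*In particular, the averaged channel has diamond norm error at most $2\varepsilon$.*

(ii) *If $m$ is replaced by $m+2\lceil\log D\rceil$ in the construction and in the costs, then the bound in (i) holds with the supremum over $\psi$ inside the expectation.*

*All implied constants are absolute.*

**Proof.** We first build a block encoding of $B_\tau/\alpha$ by the standard method for linear combinations of unitaries [3, 13]. Prepare the ancilla state
$$\sum_{k=0}^m\sqrt{\frac{|w_k|}{2m}}\,\big(|k,0\rangle+|k,1\rangle\big).$$
Apply $i\operatorname{sgn}(w_k)U_\tau(\eta x_k)$ controlled on $|k,0\rangle$, and $-i\operatorname{sgn}(w_k)U_\tau(\eta x_k)^*$ controlled on $|k,1\rangle$. Then undo the preparation. By (10), the encoded block is $B_\tau/\alpha$.

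The two passes take $2L$ controlled exponentials. The preparation and the phases take $O(m)$ gates, since the register has dimension $O(m)$. The same counts hold for the inverse and for the controlled versions.

Let $\mathcal C_\tau$ be the circuit from the result quoted above, with $B=B_\tau$ and $\varepsilon'=\varepsilon^2/8$. It has the stated size. For every $\tau$ and every unit vector $\psi$, the overlap of $\mathcal C_\tau(|0\rangle\otimes\psi)$ with $|0\rangle\otimes e^{-itB_\tau}\psi$ has real part at least $1-\varepsilon'$. The distance between these unit vectors is therefore at most $\sqrt{2\varepsilon'}=\varepsilon/2$.

It remains to compare $B_\tau$ with $H$. By Duhamel's formula,
$$e^{-itB_\tau}-e^{-itH}=-i\int_0^te^{-i(t-v)B_\tau}(B_\tau-H)e^{-ivH}\,dv.$$
The left factor in the integrand is unitary, and the right factor is unitary and non-random. Moreover, $\alpha\le2e^2\Lambda\sqrt m\le15\Lambda e^{m/2}$. Theorem 4.1 now gives
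$$\|e^{-itB_\tau}-e^{-itH}\|_{\rm s}\le t\alpha e^{-m}\le15\Lambda t\,e^{-m/2}\le\varepsilon/2.$$
This proves (i).

With the larger value of $m$, the last bound becomes $\varepsilon/(2D)$. Since $\|\cdot\|_{\rm u}\le\sqrt D\|\cdot\|_{\rm s}$, part (ii) follows. ∎

**Corollary 4.4 (Pauli sums).** *Let $H$ be a real linear combination of $L$ distinct Pauli strings on $n$ qubits, with $\|H\|\le h$. Let $t>0$ and $0<\varepsilon\le1/2$, and put $\ell:=\log(e+ht/\varepsilon)$. Then $e^{-itH}$ can be simulated with diamond norm error $\varepsilon$ by a randomized circuit with $O(1+\log\ell)$ ancillas and*
$$O\Big(L\,(n+\ell)\,\big(ht\sqrt\ell+\log(1/\varepsilon)\big)\Big)$$
*one- and two-qubit gates. The only randomness is one uniform permutation of the terms.*

**Proof.** By Example 3.5 we may take $\sigma=h$. Apply Theorem 4.3(i) with $\varepsilon/2$ in place of $\varepsilon$, so that $m=O(\ell)$.

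A non-trivial Pauli string is mapped to a single $\mathsf Z$ by a Clifford circuit with $O(n)$ gates. After this change of basis, a controlled exponential is a uniformly controlled one-qubit rotation with $O(m)$ control states. Such a rotation costs $O(m)$ gates; see Möttönen *et al.* [22]. The identity string contributes only phases on the ancillas, at the same cost. ∎

**Remark 4.5.** (i) Every block encoding of $H/\alpha$ has $\alpha\ge\|H\|$. For Pauli sums with $h=\|H\|$, Theorem 4.1 attains this lower bound up to a factor $O(\sqrt m)$, with relative error $O(\sqrt m\,e^{-m})$.

(ii) The algorithm needs an upper bound $h$ for $\|H\|$, but no other information about the spectrum or the commutators of the terms. The choice $h=\lambda$ is always allowed. It gives the cost of qubitization up to logarithmic factors, and every better bound on $\|H\|$ lowers the cost accordingly.
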